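\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
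\newcommand{\cI}{\mathcal{I}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\disc}{\mathrm{disc}}

\begin{document}

\title{Cuspidal cohomology over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sG$ be a split simple group whose Weyl group contains $-1$. We prove that over every number field, $\sG$ has a cuspidal automorphic representation with nonzero cohomology for trivial coefficients. The same holds for inner forms of $\sG$ under a local condition, which is empty in types $G_2$, $F_4$ and $E_8$. Consequently every irreducible lattice in a Lie group of one of these three types, with real or complex factors, has subgroups of finite index with arbitrarily large cuspidal cohomology. The proof pulls back the tempered cohomological parameter from an imaginary quadratic field. The resulting Eisenstein term in the twisted trace formula has a larger power of $2$ in its denominator than any term that could cancel it.
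\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field with ring of adeles $\A$, and let $\sH$ be a simply connected, absolutely almost simple group over $F$. Put $H_\infty=\sH(F\otimes\R)$, with complexified Lie algebra $\h$ and maximal compact subgroup $K_\infty$. An irreducible unitary representation $\pi_\infty$ of $H_\infty$ is called cohomological if $H^*(\h,K_\infty,\pi_\infty)\neq 0$; coefficients will be trivial throughout. For a congruence subgroup $\Gamma$, the cohomological representations in the space of cusp forms on $\Gamma\backslash H_\infty$ give the cuspidal cohomology $H^*_{\rm cusp}(\Gamma,\C)$, which is a subspace of $H^*(\Gamma,\C)$ by \cite{Bo}. When $\sH$ is anisotropic the constant functions are cusp forms, and we wish to disregard them.

\begin{defn}
The group $\sH$ \emph{has nontrivial cuspidal cohomology} if $\sH(\A)$ has an infinite-dimensional cuspidal automorphic representation $\pi$ with $\pi_\infty$ cohomological.
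\end{defn}

Whether every $\sH$ has this property is an old question. If $H_\infty$ has a discrete series, which forces $F$ to be totally real, the answer is yes by the limit multiplicity theorems of DeGeorge--Wallach \cite{DW} and Clozel \cite{Cl1}. Rohlfs--Speh \cite{RS} and Borel--Labesse--Schwermer \cite{BLS} went further by computing the Lefschetz number of a rational automorphism which induces a Cartan involution up to an inner automorphism; see also \cite{BS}. In particular, \cite{BLS} treats all split groups over totally real and CM fields. Geometric cycles, used for complex groups in \cite{Pa}, also depend on rational involutions.

A general number field admits no such automorphism. A Cartan involution of a complex factor of $H_\infty$ is antiholomorphic, so it must come from an automorphism of $F$, and most fields have none. What is known for general $F$ rests on functoriality for $\GL_n$. Labesse--Schwermer \cite{LS} and Clozel \cite{Cl2} used automorphic induction of Hecke characters to treat $\SL_2$, many of its inner forms, and $\SL_{2n}$. Base change gives further cases over special fields \cite{LS,BLS,Ra,DR}. For quasi-split classical groups one can combine automorphic induction with the descent of \cite{GRS}. We know of no corresponding result for $F_4$, $E_7$ or $E_8$. The following theorem makes no assumption on $F$.

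\begin{thm}\label{main}
Let $\sG$ be a split, simply connected, almost simple group whose Weyl group contains $-1$, that is, of type
\[A_1,\quad B_n,\quad C_n,\quad D_{2n},\quad G_2,\quad F_4,\quad E_7\quad\text{or}\quad E_8.\]
Let $F$ be any number field, and let $\sH$ be an inner form of $\sG$ over $F$ satisfying the following condition.
\begin{enumerate}
\item[(L)] If $\sH$ is nonsplit at some place above a prime $p$, then $p$ is odd, and there is a quadratic extension of $\Q_p$ which embeds in none of the fields $F_v$, $v\mid p$, over which $\sH$ is nonsplit.
\end{enumerate}
Then $\sH$ has nontrivial cuspidal cohomology. The representation $\pi$ can be chosen to be tempered at every complex place.
\end{thm}

Condition (L) imposes nothing at the real places. It holds for $\sH=\sG$. It also holds for every form of $G_2$, $F_4$ or $E_8$, as these are split at all finite places. Let $r$ be the rank of $\sG$ and $d$ its number of positive roots.

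\begin{cor}\label{lattices}
Let $\mathcal G$ be a connected semisimple Lie group with trivial centre and without compact factors, whose simple factors are real or complex groups of type $G_2$, $F_4$ or $E_8$. Every irreducible lattice in $\mathcal G$ has subgroups of finite index whose cuspidal cohomology has arbitrarily large dimension. If $\mathcal G$ is a product of $m$ complex groups, this holds in each degree $q$ with $md\le q\le m(d+r)$.
\end{cor}

\begin{remark}
The theorem does not answer the question for all $\sH$. It leaves out types $A_n$ ($n\geq2$), $D_{2n+1}$ and $E_6$, the outer forms of $D_{2n}$, and the inner forms that violate (L). A condition like (L) already occurs for quaternion algebras in \cite{LS,Cl2}.
\end{remark}

Our starting point is the work of Nair and Prasad \cite{NP}, from which we take two ideas. The first is that a cohomological parameter is recognized by its infinitesimal character, and is essentially determined by its restriction to $W_\C$. For the tempered parameter this restriction is $z\mapsto(z/\bar z)^\rho$, at every place and for every real form. We may therefore realize it on an imaginary quadratic field $k$ and pull it back to $E=Fk$, however complicated $F$ may be. This gives a Hecke character $\chi$ of a maximal torus of $\sG$ over $E$, and an induced representation $I(\chi)$ of $\sG(\A_E)$. The second idea is that the total dimension of the cohomology of a packet is independent of the packet. For $\sG(\C)$ it is always $2^r$.

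We descend $I(\chi)$ to $\sH$ by comparing trace formulas. Although $I(\chi)$ lies in the continuous spectrum, it contributes to the discrete part of the trace formula twisted by $\mathrm{Gal}(E/F)$, with coefficient $\pm2^{-r}$. For $\GL_2$ this is the term that accounts for dihedral forms in \cite{Lan}. In general it might be cancelled by cusp forms with the same Hecke eigenvalues, which we cannot exclude for an exceptional group. However, those forms come from larger Levi subgroups, so their coefficients lie in $2^{1-r}\Z$. It is thus enough to find a test function which is integral at $2$, has unit trace on $I(\chi)$, and removes the endoscopic terms. The equality of all total dimensions with $2^r$ gives the integrality at the real places. Congruences between twisted and ordinary traces are familiar from Smith theory, see \cite{TV}; here they serve to produce forms in characteristic zero. We use neither the weighted fundamental lemma nor an endoscopic classification.

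The paper is arranged as follows. Section \ref{prelim} fixes notation and recalls the matching of orbital integrals. Sections \ref{infinite} and \ref{aux} construct the test functions at the infinite and finite places. Section \ref{unique} constructs $\chi$ and proves that it is determined by its Satake parameters. Section \ref{denom} computes the denominators in the twisted trace formula. Theorem \ref{main} is proved in section \ref{proof}, and section \ref{examples} contains the proof of Corollary \ref{lattices} and some examples.

\section{Notation and preliminaries}\label{prelim}

Regard $\sG$ as a Chevalley group over $\Z$, with split maximal torus $\sT$, a fixed Borel subgroup, Weyl group $W$ and cocharacter lattice $X_*$. The Lie algebras of $\sG$ and $\sT$ are $\g$ and $\ft$. Let $\rho$ be half the sum of the positive roots, and $Z\in X_*$ the sum of the positive coroots. As $\sG$ is simply connected, $\rho$ is a character of $\sT$. Fix a Chevalley basis with $[X_\alpha,X_{-\alpha}]=H_\alpha$, and let $\omega$ be the involution
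\[\omega(t)=t^{-1}\quad(t\in\sT),\qquad \omega(X_\alpha)=-X_{-\alpha}.\]
It is inner because $-1\in W$. We write $I(\chi)$ for the representation unitarily induced from a character $\chi$ of $\sT$, locally or globally.

Let $E/F$ be a totally imaginary quadratic extension, with conjugation $x\mapsto\bar x$, and put $E_v=E\otimes_FF_v$. On the points of $\sG$ over $E$, $E_v$ or $\A_E$, define
\[\sigma(g)=\omega(\bar g),\qquad \N g=g\,\sigma(g).\]
Then $\sigma$ is the Galois involution of an inner form of $\sG$. At a real place of $F$ it is a Cartan involution of $\sG(\C)$. The fixed points of $\sigma$ in $\sT$ form the anisotropic $F$-torus
\[\sU=\{t: t\bar t=1\},\]
and $\N t=t/\bar t$ maps $\sT(E)$ to $\sU(F)$.

If $\Pi$ is an irreducible representation with $\Pi\circ\sigma\cong\Pi$, we call it \emph{$\sigma$-stable}. We then choose an operator $A$ with $A\Pi(g)=\Pi(\sigma g)A$ and $A^2=1$, and put
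\[\tr_\sigma\Pi(\phi)=\tr\big(\Pi(\phi)A\big).\]
This is well defined up to sign. Global choices are products of local ones, with $A$ fixing the spherical vector almost everywhere. Test functions are smooth and compactly supported, and at infinite places they are finite under a maximal compact subgroup.

Twisted conjugacy is the action $\delta\mapsto g^{-1}\delta\sigma(g)$. An element $\delta$ is \emph{regular} if $\N\delta$ is regular semisimple. In that case $\N\delta$ is conjugate to a rational point $\gamma$ of $\sG$, unique up to stable conjugacy \cite{Ko1}, and the twisted centralizer of $\delta$ is isomorphic to the centralizer $\sT_\gamma$ of $\gamma$. We call $\delta$ \emph{elliptic} if $\sT_\gamma$ is anisotropic. The elements with a given $\gamma$ form a \emph{stable class}. At a finite place $v$, the twisted conjugacy classes in a stable class form a torsor under $H^1(F_v,\sT_\gamma)$, since $H^1(E_v,\sG)$ is trivial. The same is true of the conjugacy classes in a regular stable class of $\sH(F_v)$.

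For $\phi_v$ on $\sG(E_v)$, let $SO_\gamma(\phi_v)$ be the sum of its twisted orbital integrals over the stable class attached to $\gamma$, or $0$ if there is no such class. Define $SO_\gamma(f_v)$ similarly for $f_v$ on $\sH(F_v)$. The two functions \emph{match} if these numbers agree for all regular $\gamma$.

\begin{defn}
A test function at a finite place is \emph{stabilizing} if it is supported on regular elliptic elements and its (twisted) orbital integrals are constant on stable classes.
\end{defn}

We use three standard facts.
\begin{enumerate}
\item[(M1)] Suppose that $v$ splits in $E$ and $\sH$ is split at $v$. Identify $\sG(E_v)$ with $\sH(F_v)\times\sH(F_v)$ so that $\sigma$ exchanges the factors. Then $\phi'\otimes\phi''$ matches $\phi'*\phi''$. The $\sigma$-stable representations are the $\pi\otimes\pi$, and $\tr_\sigma(\pi\otimes\pi)(\phi'\otimes\phi'')=\tr\pi(\phi'*\phi'')$.
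\item[(M2)] If $v$ is finite and $\sH$ is split at $v$, every $\phi_v$ has a matching $f_v$ \cite[\S3.3]{La2}. For almost all $v$ the units of the spherical Hecke algebras match \cite{Ko2}.
\item[(M3)] If $v$ is finite and $\phi_v$ is supported on regular elliptic elements, then for any $\sH$ there is a stabilizing $f_v$ matching $\phi_v$. Indeed, elliptic tori transfer to all inner forms \cite[\S10]{Ko3}, and orbital integrals can be prescribed at will on a compact open set of regular classes.
\end{enumerate}

Finally, let $\cR\subset\C$ be the localization of the ring of algebraic integers at a fixed maximal ideal above $2$.

\section{The infinite places}\label{infinite}

By \cite[Theorem 5]{NP}, the $A$-parameters $W_\C\times\SL_2(\C)\to\widehat\sG$ with the infinitesimal character of the trivial representation correspond to the standard Levi subgroups of $\widehat\sG$. The maximal torus gives the tempered parameter $z\mapsto(z/\bar z)^\rho$. The associated representation of $\sG(\C)$ is
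\[J=I(\chi_\C),\qquad \chi_\C(t)=\rho(t)/\overline{\rho(t)}.\]
It is irreducible, and it is the only tempered cohomological representation of $\sG(\C)$. Its cohomology in degree $q$ has dimension $\binom{r}{q-d}$ \cite[III.5.1]{BW}.

\begin{prop}\label{real}
Let $v$ be a real place of $F$. There are matching functions $\phi_v$ and $f_v$ with the following properties.
\begin{enumerate}
\item For a $\sigma$-stable irreducible unitary representation $\Pi$ of $\sG(E_v)=\sG(\C)$, the trace $\tr_\sigma\Pi(\phi_v)$ is $\pm1$ if $\Pi$ is cohomological, and $0$ otherwise.
\item An irreducible unitary representation $\pi$ of $\sH(F_v)$ with $\tr\pi(f_v)\ne0$ is cohomological.
\end{enumerate}
\end{prop}

\begin{proof}
We use the Lefschetz functions of \cite{La1}; see also \cite[Appendix A]{La2}. There is a function $\phi_v^0$ whose twisted trace on $\Pi$ is the Lefschetz number of $\sigma$ on the relative Lie algebra cohomology of $\Pi$. Its regular twisted orbital integrals are $1$ on elliptic elements and $0$ on the others, when compact tori have volume $1$. Every elliptic $\gamma$ is a norm, with $2^r$ twisted classes above it. Hence $SO_\gamma(\phi^0_v)$ is $2^r$ for elliptic $\gamma$ and $0$ otherwise.

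Since $-1\in W$, the group $\sH(F_v)$ has a compact Cartan subgroup. The stable orbital integrals of its Euler--Poincar\'e function are likewise a nonzero constant on the elliptic classes and $0$ elsewhere. So a multiple $f_v$ of this function matches $\phi_v=2^{-r}\phi_v^0$, and (2) holds.

For (1), let $\Pi$ be cohomological. Let $K=\sG(\C)^\sigma$, and let $\p$ be the $(-1)$-eigenspace of $\sigma$ in the complexified Lie algebra. The cohomology of $\Pi$ in degree $i$ is $\Hom_K(\wedge^i\p,\Pi)$. Only one $K$-type of $\Pi$ occurs in $\wedge^*\p$, and it has multiplicity one in $\Pi$ \cite[\S3]{VZ}. The operator $A$ commutes with $K$, so it acts on this $K$-type by a sign $\epsilon$. Thus $\sigma$ acts in degree $i$ by $\epsilon(-1)^i$, and the Lefschetz number is $\epsilon$ times the total dimension of the cohomology. Adams--Johnson packets of a complex group are singletons. By \cite[Theorem 4]{NP}, this total dimension is therefore the same for all $\Pi$, namely $\dim H^*(K,\C)=2^r$.
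\end{proof}

\section{Some auxiliary results at the finite places}\label{aux}

In this section $E/F$ is a quadratic extension of $p$-adic fields with $p$ odd, and $\cO$ is the ring of integers of $E$. We use Bruhat's theorem that $I(\chi)$ is irreducible if $\chi$ is unitary and has trivial stabilizer in $W$.

\begin{defn}
A pair $(\theta,\phi)$, consisting of a character $\theta$ of the compact group $\sU(F)$ and a test function $\phi$ on $\sG(E)$, is \emph{good} if:
\begin{enumerate}
\item $I(\theta\circ\N)$ is irreducible;
\item $\phi$ is supported on regular elliptic elements;
\item $\tr_\sigma\Pi(\phi)\in\cR$ for all $\sigma$-stable irreducible $\Pi$, and this trace is a unit of $\cR$ for $\Pi=I(\theta\circ\N)$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{good}
Good pairs exist.
\end{lemma}

\begin{proof}
Choose $z\in E^\times$ with $z\bar z=1$ which topologically generates a subgroup isomorphic to $\Z_p$. Put $t=Z(z)\in\sU(F)$. Both $t$ and $\N t=t^2$ are regular. The Laurent polynomial
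\[P(Y)=\sum_{x\in W}Y^{\langle x\rho,Z\rangle}\]
has leading coefficient $1$, since $\langle x\rho,Z\rangle<\langle\rho,Z\rangle$ for $x\ne1$. Roots of unity of odd order have distinct images in the residue field of $\cR$. We can therefore choose a root of unity $\zeta$, of $p$-power order greater than $2\langle\rho,Z\rangle$, such that $P(\zeta)$ is a unit of $\cR$.

Take a character $\eta$ of the norm one subgroup of $E^\times$ with $\eta(z)^2=\zeta$. Put $\theta=\eta\circ\rho$ and $\chi=\theta\circ\N$. Then $(x\chi)(t)=\zeta^{\langle x\rho,Z\rangle}$, so $\chi$ has trivial stabilizer in $W$. By \cite{vD}, the value at $t$ of the ordinary character of $I(\chi)$ is
\[P(\zeta)\prod_{\alpha>0}|1-\alpha(t)|_E^{-1}.\]
The product is a power of $p$, so this value is a unit of $\cR$.

Let $K$ be a small compact open subgroup of $\sG(E)$ normalized by $t$ and $\sigma$, and put $\phi=\vol(K)^{-1}1_{tK}$. If $K$ is small enough, (2) holds and the character of $I(\chi)$ is constant on $tK$. For any $\sigma$-stable $\Pi$, the operator $\Pi(t)$ on $\Pi^K$ has finite order and commutes with the involution $A$. Decomposing $\Pi^K$ under $A$, we see that $\tr_\sigma\Pi(\phi)$ lies in $\cR$ and that
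\[\tr_\sigma\Pi(\phi)=\tr\big(\Pi(t)A\mid\Pi^K\big)\equiv\tr\big(\Pi(t)\mid\Pi^K\big)\pmod{2\cR}.\]
This gives (3).
\end{proof}

To remove the endoscopic terms we need a good pair with $\phi$ stabilizing. This requires averaging over $2^r$ twisted classes without losing integrality. Gauss sums like the one in the next proof are familiar from supercuspidal character formulas \cite{AS}.

\begin{prop}\label{stab}
Suppose that $E/F$ is ramified, that $F/\Q_p$ is unramified, and that $p$ exceeds a bound depending only on $\sG$. Then there is a good pair $(\theta,\phi)$ with $\phi$ stabilizing.
\end{prop}

\begin{proof}
Choose a uniformizer $\varpi$ of $E$ with $\bar\varpi=-\varpi$, and let $\mathbb F$ be the common residue field. Let $K_n$ be the principal congruence subgroup of $\sG(\cO)$ of level $\varpi^n$, and $T_n=\sT(E)\cap K_n$. We take $p$ so large that:
\begin{itemize}
\item $\exp$ maps $\varpi^n\g(\cO)$ bijectively to $K_n$ for $n\geq 1$, and the Campbell--Hausdorff formula applies;
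\item all $\alpha(Z)$ and $\langle\rho,H_\alpha\rangle$ are prime to $p$;
\item $\rho$ and $Z$ have trivial stabilizers in $W$ modulo $p$;
\item the results of \cite{Roc} apply.
\end{itemize}

\emph{Step 1: construction.}
Let $\psi$ be a character of $F$ which is trivial on the maximal ideal but not on the ring of integers. Extend $\rho$ to $\g$ by zero on the root spaces, and put
\[\Psi(Y)=\psi\big(\tr_{E/F}(\varpi^{-3}\langle\rho,Y\rangle)\big),\qquad Y\in\varpi\g(\cO).\]
Since $\langle\rho,\sigma Y\rangle=-\overline{\langle\rho,Y\rangle}$, the character $\Psi$ is $\sigma$-invariant. The formula $\xi(\exp Y)=\Psi(Y)$ defines a character $\xi$ of the abelian group $K_2/K_4$, invariant under $\sigma$ and $\sT(\cO)$. Choose $\theta$ with $\theta(\exp Y)=\Psi(Y/2)$ for all $\sigma$-fixed $Y\in\varpi\ft(\cO)$. Then $\chi=\theta\circ\N$ agrees with $\xi$ on $T_2$. In particular $\chi$ has trivial stabilizer in $W$, and $I(\chi)$ is irreducible.

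Let $u\in F$ be a unit which is not a square, and put $t=\exp(\varpi Z)\in\sU(F)$. Let $\mu$ run over representatives of $X_*/2X_*$, and put $\delta_\mu=t\,\mu(u)$. Let $\phi_\mu$ be the function supported on $K_2\delta_\mu$ with
\[\phi_\mu(k\delta_\mu)=\vol(K_2)^{-1}\xi(k)^{-1},\qquad k\in K_2,\]
and put $\phi=2^{-r}\sum_\mu\phi_\mu$.

\emph{Step 2: traces.}
Let $\chi'$ be a character of $\sT(\cO)$ extending $\xi|_{T_2}$. Every $\chi'\circ\alpha^\vee$ has conductor $4$. So the type attached to $\chi'$ by Roche is the character of $\sT(\cO)K_2$ which extends $\chi'$ and $\xi$. By \cite[Theorems 7.7 and 8.2]{Roc}, it is a type for the principal series component of $\chi'$, and its Hecke algebra is commutative because $\chi'$ has trivial stabilizer in $W$. Distinct extensions $\chi'$ are not $W$-conjugate. It follows that in any irreducible $\Pi$, the $\xi$-eigenspace of $K_2$ has dimension at most one. For $\Pi=I(\chi)$ it is a line on which $\sT(\cO)$ acts by $\chi$.

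Suppose that $\Pi$ is $\sigma$-stable and this eigenspace is a line. On it, $A$ acts by a sign and $\sT(\cO)$ acts by a $\sigma$-invariant character $\chi'$. As $\sigma(\mu(u))=\mu(u)^{-1}$, the map $\mu\mapsto\chi'(\mu(u))$ is a character of $X_*/2X_*$. Hence
\[\tr_\sigma\Pi(\phi)=\pm\chi'(t)\cdot2^{-r}\sum_\mu\chi'(\mu(u))\]
is either zero or a root of unity. For $\chi'=\chi$ it is a root of unity, because $\N(\mu(u))=1$. If the eigenspace is zero, so is the trace.

\emph{Step 3: the support.}
Put $\sigma_\mu=\Ad(\mu(u))\circ\sigma$. This is an involution fixing $t$. Let $K_n^\mu$ be its group of fixed points in $K_n$. Since $K_1$ is a pro-$p$ group with $p$ odd, every element of $K_2\delta_\mu$ is twisted conjugate under $K_2$ to an element of $K_2^\mu\delta_\mu$. The operator $\mathrm{ad}\,Z$ is invertible modulo $\varpi$ on the root spaces. By successive approximation, every element of $K_2^\mu t$ is then conjugate under $K_1^\mu$ to an element $st$ with $s\in T_2\cap\sU(F)$.

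Thus $\phi_\mu$ is supported on twisted conjugates of the elements $s\delta_\mu$. Their norms $(st)^2$ are regular with centralizer $\sU$, so they are regular elliptic. The group $H^1(F,\sU)$ is $X_*\otimes(F^\times/N_{E/F}E^\times)$, and $u$ is not a norm. Hence for fixed $s$, the $s\delta_\mu$ represent the twisted classes in one stable class.

Suppose that $g^{-1}s\delta_\mu\sigma(g)=s'\delta_{\mu'}$. Taking norms shows that $g$ normalizes $\sT$ and that its image in $W$ fixes $Z$ modulo $p$. So $g\in\sT(E)$, and it follows that $s=s'$, $\mu=\mu'$ and $g\in\sU(F)$. Therefore only $\phi_\mu$ contributes to the twisted orbital integral of $\phi$ at $s\delta_\mu$, and the integrand is supported on $\sU(F)K_1^\mu K_2$.

\emph{Step 4: orbital integrals.}
The function $\phi_\mu$ is invariant under twisted conjugation by $K_2$. The double cosets of $\sU(F)$ and $K_2$ in $\sU(F)K_1^\mu K_2$ are represented by the elements $g_y=\exp(\varpi Y)$, where
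\[Y=\sum_{\alpha>0}y_\alpha\big(X_\alpha+u^{-\langle\alpha,\mu\rangle}X_{-\alpha}\big)\]
and the $y_\alpha\in F$ run over representatives of $\mathbb F$. Each has measure $\vol(K_2)/\vol(T_2\cap\sU(F))$. So the twisted orbital integral of $\phi_\mu$ at $s\delta_\mu$ is
\[\frac{\xi(s)^{-1}}{\vol(T_2\cap\sU(F))}\sum_y\xi\big(g_y^{-1}(st)\,g_y\,(st)^{-1}\big)^{-1}.\]
By the Campbell--Hausdorff formula, the logarithm of the commutator has the same $\ft$-component as $\frac12\varpi^3[Y,[Y,Z]]$ modulo $\varpi^4$. The sum over $y$ is therefore
\[\prod_{\alpha>0}\ \sum_{y_\alpha\in\mathbb F}\psi\big(-2u^{-\langle\alpha,\mu\rangle}\alpha(Z)\langle\rho,H_\alpha\rangle\,y_\alpha^2\big).\]
Multiplying the coefficient of a quadratic Gauss sum by $u$ changes its sign. So this product is $(-1)^{\langle2\rho,\mu\rangle}$ times its value at $\mu=0$. Since $\langle\rho,\mu\rangle$ is an integer, it does not depend on $\mu$. Hence $\phi$ is stabilizing.
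\end{proof}

\section{Existence and uniqueness of a Hecke character}\label{unique}

We return to a number field $F$ and a group $\sH$ as in Theorem \ref{main}. Choose two odd primes $p_0,p_1$ which are unramified in $F$ and above which $\sH$ is split, with $p_0$ large enough for Proposition \ref{stab}. Choose places $w\mid p_0$ and $w'\mid p_1$ of $F$. Let $S$ consist of $w$, $w'$ and the finite places at which $\sH$ is nonsplit.

By (L), there is an imaginary quadratic field $k\subset\C$, ramified at $p_0$ and $p_1$, such that $k\otimes_\Q F_v$ is a field for all $v\in S$. Put $E=Fk$. For each $v\in S$ fix a good pair $(\theta_v,\phi_v)$ by Lemma \ref{good}, with $\phi_w$ stabilizing by Proposition \ref{stab}. We identify each archimedean completion of $E$ with $\C$ through the embedding that extends $k\subset\C$.

\begin{lemma}\label{exist}
There is a unitary $\sigma$-invariant character $\chi$ of $\sT(E)\backslash\sT(\A_E)$ which equals $\chi_\C$ at every infinite place of $E$, and equals $\theta_v\circ\N$ at every $v\in S$.
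\end{lemma}

\begin{proof}
Let $\sU_1$ be the norm one torus of $k/\Q$. The circle $\sU_1(\R)$ embeds in the compact group $\sU_1(\Q)\backslash\sU_1(\A_\Q)$, so this group has a character $\eta$ with $\eta_\infty(z)=z$. Then $\theta'=\eta\circ N_{E/k}\circ\rho$ is an automorphic character of $\sU(\A)$, and $\theta'\circ\N$ equals $\chi_\C$ at every infinite place.

For $v\in S$, extend $\theta_v/\theta'_v$ to a character of finite order of $\sT(E_v)$. Finitely many local characters of finite order are the components of a Hecke character of finite order \cite[Chapter X]{AT}. So these extensions come from a character $\theta''$ of finite order of $\sT(E)\backslash\sT(\A_E)$. It is trivial at infinity, as $E$ is totally imaginary. Take $\chi=(\theta'\theta'')\circ\N$.
\end{proof}

\begin{lemma}\label{slopes}
Let $\chi'$ be a character of $\sT(E)\backslash\sT(\A_E)$ such that $I(\chi'_\infty)$ has the infinitesimal character of the trivial representation. Suppose that $\chi'_\p$ is $W$-conjugate to $\chi_\p$ for almost all primes $\p$ of $E$. Then $\chi'$ is $W$-conjugate to $\chi$.
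\end{lemma}

\begin{proof}
At each infinite place, $\chi'$ has the form $t\mapsto\nu_1(t)\overline{\nu_2(t)}$ with $\nu_1,\nu_2\in W\rho$. Thus $\chi'$ is algebraic, as is $\chi$. Fix an embedding $j:E\to\C$ extending $k\subset\C$. After conjugating $\chi'$ by $W$, we may assume that both characters have exponent $\rho$ at $j$.

Let $\p$ be an unramified prime of degree one over a rational prime $p$, at which $\chi$ and $\chi'$ are unramified and $\chi'_\p=x\chi_\p$ with $x\in W$. Choose a $p$-adic valuation on $\overline\Q\subset\C$, with $p$ of valuation $1$, for which $j$ induces $\p$. No other embedding of $E$ induces $\p$. Evaluating the characters on a generator of a suitable power of $\p$ shows that, for every $\mu\in X_*$, both $\chi_\p(\mu(\varpi_\p))$ and $\chi'_\p(\mu(\varpi_\p))$ have valuation $-\langle\rho,\mu\rangle$. Hence $x\rho=\rho$, and $x=1$. So $\chi'$ and $\chi$ agree on a set of primes of density one, and they are equal.
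\end{proof}

We now fix a $\sigma$-stable irreducible constituent $\Pi^0=\otimes_v\Pi^0_v$ of $I(\chi)$ of multiplicity one, as follows. At the infinite places and for $v\in S$, the representation $I(\chi_v)$ is irreducible. At the other places where $\chi$ and $E$ are unramified, take the spherical constituent. At the remaining places, take the constituent that is generic for a Whittaker character invariant under $g\mapsto\bar g$. It is unique and has multiplicity one by \cite{Rod}. It is $\sigma$-stable because $I(\chi_v)\circ\sigma\cong I(\chi_v)$ and $\omega$ is inner.

\section{Denominators in the twisted trace formula}\label{denom}

For a test function $\phi$ on $\sG(\A_E)$, the discrete part of the twisted trace formula \cite[\S4]{Ar} is
\begin{equation}\label{idisc}
I^\sigma_\disc(\phi)=\sum_{\sM}\frac{|W_\sM|}{|W|}\sum_s\big|\det(s-1\mid\fa_\sM)\big|^{-1}\tr\big(\cI_\sM(\phi)\,U_s\big).
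\end{equation}
Here $\sM$ runs over the Levi subgroups of $\sG$ containing $\sT$, and $\fa_\sM$ is the real Lie algebra of the split centre of $\sM$. The representation $\cI_\sM$ is induced from the discrete spectrum of $\sM(E)\backslash\sM(\A_E)^1$. The element $s$ runs over the elements of $W\sigma$ which normalize $\sM$ and have no nonzero fixed vector in $\fa_\sM$, taken modulo $W_\sM$. The unitary operator $U_s$ is the standard intertwining operator composed with $\sigma$. It satisfies $U_s\cI_\sM(g)=\cI_\sM(\sigma g)U_s$, and the functional equation of intertwining operators gives $U_s^2=1$ whenever $s^2\in W_\sM$.

The sum converges absolutely by \cite{Mu}. We can therefore write
\[I^\sigma_\disc(\phi)=\sum_\Pi a(\Pi)\tr_\sigma\Pi(\phi),\]
where $\Pi$ runs over the $\sigma$-stable irreducible unitary representations of $\sG(\A_E)$.

\begin{prop}\label{parity}
Suppose that $\Pi_\infty$ has the infinitesimal character of the trivial representation. Then $2^ra(\Pi)$ is an integer, and
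\[2^ra(\Pi)\equiv\sum_{\chi'}\,[I(\chi'):\Pi]\pmod2.\]
The sum is over the $W$-orbits of characters $\chi'$ of $\sT(E)\backslash\sT(\A_E)^1$ with $\chi'_\infty$ invariant under $\sigma$, and the brackets denote multiplicity.
\end{prop}

\begin{proof}
Decompose $\cI_\sM=\bigoplus_\nu\cI_{\sM,\nu}$ according to the infinitesimal character $\nu$ of the inducing representation of $\sM(E\otimes\R)$. Only those $\nu$ which lie over the infinitesimal character of $\Pi_\infty$ matter. The latter is regular, so $N_W(\sM)/W_\sM$ acts freely on these $\nu$.

The operator $U_s$ carries $\cI_{\sM,\nu}$ to $\cI_{\sM,s\nu}$, so the pair $(s,\nu)$ contributes only if $s\nu=\nu$. Then $s^2\in N_W(\sM)$ fixes $\nu$, and hence $s^2\in W_\sM$. Since $s$ has no fixed vector, it acts on $\fa_\sM$ by $-1$. But $\sigma$ itself normalizes $\sM$ and acts on $\fa_\sM$ by $-1$. Therefore $s=\sigma$ modulo $W_\sM$, and the determinant in \eqref{idisc} has absolute value $2^{\dim\fa_\sM}$.

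The $W$-orbit of $(\sM,\nu)$ has $|W|/|W_\sM|$ elements, and they contribute equally by the functional equation. The $\Pi$-isotypic part of $\cI_{\sM,\nu}$ is $\Pi\otimes V_{\sM,\nu}$ with $V_{\sM,\nu}$ of finite dimension. On it $U_\sigma=A\otimes u_{\sM,\nu}$, where $u_{\sM,\nu}$ is an involution. Thus
\[a(\Pi)=\sum_{(\sM,\nu)}2^{-\dim\fa_\sM}\tr u_{\sM,\nu},\]
summed over the $W$-orbits of pairs with $\sigma\nu=\nu$. Each trace is an integer congruent to $\dim V_{\sM,\nu}$ modulo $2$. We have $\dim\fa_\sM\le r$, with equality only for $\sM=\sT$. The proposition follows.
\end{proof}

\section{Proof of the main theorem}\label{proof}

Let $I^\sH_\disc$ be the discrete part of the ordinary trace formula for $\sH$. It is given by the analogue of \eqref{idisc} without $\sigma$.

\begin{prop}\label{compare}
Let $\phi=\otimes\phi_v$ and $f=\otimes f_v$ match at all places. Suppose that both are stabilizing at $w$ and supported on regular elliptic elements at $w'$. Then, for Tamagawa measures, $I^\sigma_\disc(\phi)=I^\sH_\disc(f)$.
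\end{prop}

\begin{proof}
Both functions are supported on regular elliptic elements at two places. By the simple form of the invariant trace formula (\cite[\S7]{Ar}, with \cite{KR} in the twisted case), each side equals the sum over the rational regular elliptic (twisted) classes of the orbital integral times the volume of the centralizer.

Group these classes according to the stable class $\gamma$ in $\sG(F)$. Since $\sG$ is simply connected, the part attached to $\gamma$ is the sum of the adelic $\kappa$-orbital integrals, with $\kappa$ running over the $\mathrm{Gal}(\overline F/F)$-invariants in $\widehat\sT_\gamma$. See \cite{Ko3} for $\sH$, and \cite[Chapter 4]{La2} or \cite[Chapter 6]{KS} for the twisted case.

Only those $\gamma$ with $\sT_\gamma$ anisotropic at $w$ contribute. For them, the local Galois invariants in $\widehat\sT_\gamma$ at $w$ form a finite group, dual to $H^1(F_w,\sT_\gamma)$, and this group contains the global invariants. So each $\kappa\ne1$ gives a nontrivial character of $H^1(F_w,\sT_\gamma)$. The $\kappa$-orbital integral at $w$ then vanishes, since the function at $w$ is stabilizing. The two sides thus reduce to $\sum_\gamma\prod_vSO_\gamma(\phi_v)$ and $\sum_\gamma\prod_vSO_\gamma(f_v)$, which are equal.
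\end{proof}

The next lemma is due to Wallach \cite{Wa} at the infinite places and to Clozel \cite{Cl3} in general.

\begin{lemma}\label{cusp}
A representation $\pi$ in the discrete spectrum of $\sH$ which is tempered at a finite place $v$ is cuspidal.
\end{lemma}

\begin{proof}
Otherwise $\pi$ has a cuspidal exponent along a proper parabolic subgroup. By square integrability, its real part is a combination of simple roots with negative coefficients. The constant term factors through the Jacquet module of $\pi_v$, so this real part is the restriction of that of an exponent of $\pi_v$. By Casselman's criterion for temperedness, the coefficients are then nonnegative, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a finite place $v_0$ of $F$ which splits in $E$, and let $\Sigma$ consist of $v_0$ and the complex places of $F$. All places in $\Sigma$ split in $E$ and lie outside $S$. By (M1), $\Pi^0_\Sigma=\pi^0\otimes\pi^0$ for an irreducible representation $\pi^0$ of $\sH(F_\Sigma)$. It is tempered, and it equals $J$ at the complex places.

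\emph{The test function outside $\Sigma$.}
At the real places take the functions of Proposition \ref{real}. At $v\in S$ take the functions $\phi_v$ of the good pairs. Choose a $\sigma$-stable compact open subgroup $K=\prod K_v$, over the finite places outside $\Sigma$, such that $\Pi^0$ has $K$-fixed vectors and $\phi_v$ is bi-invariant under $K_v$ for $v\in S$. Let $\mathcal X$ be the set of $\Pi$ such that
\begin{itemize}
\item $a(\Pi)\ne0$, and $\Pi_\infty$ has the infinitesimal character of the trivial representation;
\item $\Pi_\Sigma\cong\Pi_\Sigma^0$, and $\Pi$ has $K$-fixed vectors.
\end{itemize}
It is finite, since spaces of automorphic forms of given level, infinitesimal character and $K_\infty$-type have finite dimension, and only finitely many $\Pi_\infty$ can occur.

The $K_v$-fixed vectors of inequivalent representations are inequivalent simple modules for the Hecke algebra. So, by the density theorem, we can choose $K_v$-bi-invariant functions $\phi_v$ at the finite places $v\notin S\cup\Sigma$, almost all of them the unit element, with the following property. For $\Pi\in\mathcal X$, the product of the $\tr_\sigma\Pi_v(\phi_v)$ over these places is $\pm1$ if $\Pi_v\cong\Pi_v^0$ at all of them, and is $0$ otherwise.

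Choose matching functions $f_v$ at all $v\notin\Sigma$ by Proposition \ref{real}, (M2) and (M3), with $f_v$ stabilizing for $v\in S$.

\emph{Separation of representations.}
At $\Sigma$ take $\phi'\otimes\phi''$ and $\phi'*\phi''$, with $\phi',\phi''$ arbitrary. By (M1), Proposition \ref{compare} becomes an identity of absolutely convergent series
\[\sum_\tau c^\sigma(\tau)\tr\tau(\phi'*\phi'')=\sum_\tau c^\sH(\tau)\tr\tau(\phi'*\phi''),\]
where $\tau$ runs over the irreducible unitary representations of $\sH(F_\Sigma)$. Linear independence of characters \cite[Lemma 6.1]{LL} gives $c^\sigma(\tau)=c^\sH(\tau)$ for each $\tau$.

\emph{Nonvanishing.}
By Proposition \ref{real}, only representations with the infinitesimal character of the trivial representation contribute to $c^\sigma(\pi^0)$. Hence
\[2^rc^\sigma(\pi^0)=\sum_{\Pi\in\mathcal X}2^ra(\Pi)\prod_{v\notin\Sigma}\tr_\sigma\Pi_v(\phi_v).\]
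Every product on the right lies in $\cR$. Suppose that a term does not lie in $2\cR$. Then $2^ra(\Pi)$ is odd, so by Proposition \ref{parity}, $\Pi$ is a constituent of some $I(\chi')$. Also $\Pi_v\cong\Pi_v^0$ at all finite $v\notin S$. Lemma \ref{slopes} shows that $\chi'\in W\chi$. As $I(\chi_v)$ is irreducible at the infinite places and for $v\in S$, we get $\Pi\cong\Pi^0$.

Conversely, $2^ra(\Pi^0)$ is odd by Proposition \ref{parity} and Lemma \ref{slopes}, because $\Pi^0$ has multiplicity one in $I(\chi)$. In particular $\Pi^0\in\mathcal X$. Its product of local traces is a unit of $\cR$, by Proposition \ref{real} and the definition of a good pair. So $2^rc^\sigma(\pi^0)$ is a unit of $\cR$, and
\[c^\sH(\pi^0)=c^\sigma(\pi^0)\ne0.\]

\emph{Conclusion.}
Some representation $\pi$ contributing to $I^\sH_\disc$ therefore has $\pi_\Sigma\cong\pi^0$ and $\tr\pi_v(f_v)\neq0$ at all real places $v$. It is cohomological at the real places by Proposition \ref{real}, and it equals $J$ at the complex places. Thus $\pi_\infty$ is cohomological, and its infinitesimal character is regular.

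A term of $I^\sH_\disc$ attached to a proper Levi subgroup requires a nontrivial Weyl group element fixing the inducing infinitesimal character, which regularity excludes. So $\pi$ occurs in the discrete spectrum of $\sH$. Since $\pi_{v_0}$ is tempered, $\pi$ is cuspidal by Lemma \ref{cusp}. It is infinite-dimensional because $\pi_{v_0}$ is a tempered representation of the noncompact group $\sH(F_{v_0})$.
\end{proof}

\section{Lattices and some examples}\label{examples}

\begin{proof}[Proof of Corollary \ref{lattices}]
The lattice is arithmetic by \cite{Ma}, or by \cite{Co,GS} for $F_{4(-20)}$. So it is commensurable with the image of a congruence subgroup of a group $\sH$ over a number field $F$, where $H_\infty$ is the product of $\mathcal G$ and a compact group. In types $G_2$, $F_4$ and $E_8$, the group $\sG$ is simply connected and is its own automorphism group. By Kneser's theorem $\sH$ is then split at all finite places, and Theorem \ref{main} applies.

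Let $\pi=\pi_\infty\otimes\pi_f$ be the resulting representation. It is trivial on the compact factors of $H_\infty$, being cohomological. By strong approximation, the cuspidal cohomology of $\sH(F)\cap K_f$, for $K_f$ compact open, contains
\[H^*(\h,K_\infty,\pi_\infty)\otimes\pi_f^{K_f}.\]
Its dimension is unbounded as $K_f$ shrinks, since $\pi_f$ is infinite-dimensional. Cuspidal cohomology injects on passing to a subgroup of finite index, and this gives the first assertion.

If $\mathcal G$ is a product of $m$ complex groups, then $\pi_\infty=J^{\otimes m}$. Its cohomology in degree $q$ has dimension $\binom{mr}{q-md}$, which gives the second assertion.
\end{proof}

\begin{example}
The field $F=\Q[x]/(x^5-x-1)$ has one real and two complex places. Its Galois closure has group $S_5$, and it has no nontrivial automorphism. So it provides no automorphism of Cartan type, and it cannot be reached from a totally real field by solvable base change. By Theorem \ref{main}, each of the Chevalley groups $G_2(\cO_F)$, $F_4(\cO_F)$, $E_7(\cO_F)$ and $E_8(\cO_F)$ has a congruence subgroup with nonzero cuspidal cohomology.
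\end{example}

\begin{example}
Every cocompact lattice in $G_2(\C)$, $F_4(\C)$ or $E_8(\C)$ has subgroups of finite index with arbitrarily large Betti numbers in each of the following degrees.
\[
\begin{array}{c|c|c}
\mathcal G&\text{dimension of the symmetric space}&\text{degrees}\\ \hline
G_2(\C)&14&6\le q\le8\\
F_4(\C)&52&24\le q\le28\\
E_8(\C)&248&120\le q\le128
\end{array}
\]
For $\SL_2(\C)$ the corresponding degrees are $1$ and $2$. There Theorem \ref{main} concerns the first Betti number of arithmetic hyperbolic $3$-manifolds, and recovers cases already known from \cite{LS,Cl2}.
\end{example}

\begin{remark}
The hypothesis $-1\in W$ makes $\sigma$ the Galois involution of an inner form of $\sG$. If instead one uses the longest element of $W$ when it is not $-1$, it has fixed vectors in $\fa_\sT$. The torus then does not contribute to \eqref{idisc}, and the argument gives nothing for $\SL_3$ or the split group $E_6$.
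\end{remark}

\begin{thebibliography}{GRS}

\bibitem[AS]{AS} J. Adler and L. Spice, \emph{Supercuspidal characters of reductive $p$-adic groups}, Amer. J. Math. 131 (2009).

\bibitem[Ar]{Ar} J. Arthur, \emph{The invariant trace formula II. Global theory}, J. Amer. Math. Soc. 1 (1988).

\bibitem[AT]{AT} E. Artin and J. Tate, \emph{Class field theory}, Benjamin, 1968.

\bibitem[BS]{BS} D. Barbasch and B. Speh, \emph{Cuspidal representations of reductive groups}, preprint, 2008.

\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. 14, 1981.

\bibitem[BLS]{BLS} A. Borel, J.-P. Labesse and J. Schwermer, \emph{On the cuspidal cohomology of $S$-arithmetic subgroups of reductive groups over number fields}, Compositio Math. 102 (1996).

\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

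\bibitem[Cl1]{Cl1} L. Clozel, \emph{On limit multiplicities of discrete series representations in spaces of automorphic forms}, Invent. Math. 83 (1986).

\bibitem[Cl2]{Cl2} L. Clozel, \emph{On the cuspidal cohomology of arithmetic subgroups of $\SL(2n)$ and the first Betti number of arithmetic $3$-manifolds}, Duke Math. J. 55 (1987).

\bibitem[Cl3]{Cl3} L. Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. 72 (1993).

\bibitem[Co]{Co} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).

\bibitem[DR]{DR} N. Darshan and A. Raghuram, \emph{Cuspidal cohomology for $\GL(n)$ over a number field}, preprint.

\bibitem[DW]{DW} D. DeGeorge and N. Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$}, Ann. of Math. 107 (1978).

\bibitem[vD]{vD} G. van Dijk, \emph{Computation of certain induced characters of $p$-adic groups}, Math. Ann. 199 (1972).

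\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[GS]{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem[Ko1]{Ko1} R. Kottwitz, \emph{Rational conjugacy classes in reductive groups}, Duke Math. J. 49 (1982).

\bibitem[Ko2]{Ko2} R. Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compositio Math. 60 (1986).

\bibitem[Ko3]{Ko3} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

\bibitem[KR]{KR} R. Kottwitz and J. Rogawski, \emph{The distributions in the invariant trace formula are supported on characters}, Canad. J. Math. 52 (2000).

\bibitem[KS]{KS} R. Kottwitz and D. Shelstad, \emph{Foundations of twisted endoscopy}, Ast\'erisque 255 (1999).

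\bibitem[La1]{La1} J.-P. Labesse, \emph{Pseudo-coefficients tr\`es cuspidaux et $K$-th\'eorie}, Math. Ann. 291 (1991).

\bibitem[La2]{La2} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, with Appendix A by L. Clozel and J.-P. Labesse, Ast\'erisque 257 (1999).

\bibitem[LL]{LL} J.-P. Labesse and R. Langlands, \emph{$L$-indistinguishability for $\SL(2)$}, Canad. J. Math. 31 (1979).

\bibitem[LS]{LS} J.-P. Labesse and J. Schwermer, \emph{On liftings and cusp cohomology of arithmetic groups}, Invent. Math. 83 (1986).

\bibitem[Lan]{Lan} R. Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Studies 96, 1980.

\bibitem[Ma]{Ma} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mu]{Mu} W. M\"uller, \emph{The trace class conjecture in the theory of automorphic forms}, Ann. of Math. 130 (1989).

\bibitem[NP]{NP} A. Nair and D. Prasad, \emph{Cohomological representations for real reductive groups}, J. London Math. Soc. 104 (2021).

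\bibitem[Pa]{Pa} P. Paul, \emph{Geometric cycles in compact Riemannian locally symmetric spaces of type IV and automorphic representations of complex simple Lie groups}, arXiv:1912.04330.

\bibitem[Ra]{Ra} C. S. Rajan, \emph{On the non-vanishing of the first Betti number of hyperbolic three manifolds}, arXiv:math/0302226.

\bibitem[Roc]{Roc} A. Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).

\bibitem[Rod]{Rod} F. Rodier, \emph{Whittaker models for admissible representations of reductive $p$-adic split groups}, Proc. Sympos. Pure Math. 26, 1973.

\bibitem[RS]{RS} J. Rohlfs and B. Speh, \emph{Automorphic representations and Lefschetz numbers}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[TV]{TV} D. Treumann and A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

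\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).

\bibitem[Wa]{Wa} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in Operator algebras and group representations II, Pitman, 1984.

\end{thebibliography}

\end{document}
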